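\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools,mathrsfs,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\sO}{\mathscr O}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\sA}{\mathsf A}
\newcommand{\sm}{\mathsf m}
\newcommand{\ub}{\bar u}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Blow-up for the Cahn--Hilliard equation]{Finite-time blow-up for the
deterministic and stochastic Cahn--Hilliard equation in high dimensions}
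\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Cahn--Hilliard equation with constant mobility and a smooth
double-well potential can blow up in finite time. Suppose that the derivative
of the potential grows like $|u|^{q-1}u$, where $q>1$ is close to $1$, and that
the dimension is large. Then, on every bounded smooth domain and on the torus,
there are smooth initial data, arbitrarily small in $H^1$, whose solutions
become unbounded. On the torus, blow-up occurs almost surely under transport
noise. Hence no superlinear power bound on the nonlinearity, however weak,
ensures global regularity in all dimensions. The singularity originates from a
discretely self-similar solution, which we construct from an invasion front
travelling towards the origin.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the failure of global regularity for
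\begin{equation}\tag{SCH}\label{SCH}
\left\{\begin{aligned}
\dd u+\Delta^2u\,\dd t&=\Delta\Phi'(u)\,\dd t
 +\sum_{n\ge1}\psi_n(u,\nabla u)\,\dd W^n(t)&&\text{in }(0,\infty)\times\sO,\\
\partial_{\mathbf n}u&=\partial_{\mathbf n}\Delta u=0
 &&\text{on }(0,\infty)\times\partial\sO,\\
u(0)&=u_0&&\text{in }\sO.
\end{aligned}\right.
\end{equation}
Here $\sO\subset\R^d$ is a bounded $C^\infty$ domain, or a flat torus, in which
case there are no boundary conditions. The potential $\Phi$ is smooth and grows
superquadratically, so the nonlinearity has the stabilising sign at large
values of $u$. Global regularity results for such potentials restrict the
dimension. We prove that some restriction is necessary.

\subsection{Deterministic setting}
Without noise, \eqref{SCH} is the equation of Cahn and Hilliard \cite{CH},
\begin{equation}\label{CH}
\partial_tu=\Delta\big(-\Delta u+\Phi'(u)\big).
\end{equation}
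It is the $H^{-1}$-gradient flow of $\int\frac12|\nabla u|^2+\Phi(u)$. If
$\Phi''$ is bounded below, monotonicity gives unique global weak solutions in
every dimension. There is no maximum principle, so their boundedness is a
separate question.

If $\Phi'$ grows at most linearly, then solutions stay bounded on finite time
intervals in every dimension. Caffarelli and Muler \cite{CM} obtained a bound
uniform in time for potentials that are quadratic outside an interval. For
$\Phi'(s)=|s|^{q-1}s$ on $\R^d$, \'Alvarez-Caudevilla and Galaktionov \cite{AG}
showed that there is no blow-up if $q\le\frac{d+2}{d-2}$, and left open whether
it occurs for larger $q$. Kostianko, Sun and Zelik \cite{KSZ} developed a theory
of strong solutions for supercritical monotone nonlinearities, in which further
regularity again needs a growth restriction depending on $d$. Blow-up is well
known when the sign of the nonlinearity is reversed; see the references in
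\cite{AG}.

\subsection{Stochastic setting}
Agresti and Veraar \cite{AV} proved global well-posedness of \eqref{SCH} when
$\Phi''$ is bounded below and grows with exponent at most $4/d$. For the quartic
potential this means $d\le2$. Bau, Chiusole, Geiss, Klioba and Werner
\cite{BCGKW} reached $d\le4$ for this potential, with transport-type noise and
data in critical Besov spaces. Their global solutions are continuous in space
and time for $t>0$. Their work is our starting point. We ask whether a
conclusion of this kind can hold for smooth double-well potentials irrespective
of the dimension.

\subsection{Scaling and criticality}
Let $f(s)=|s|^{q-1}s$ and $\alpha=\frac2{q-1}$. The equation
\begin{equation}\label{pure}
\partial_tu=\Delta\big(-\Delta u+f(u)\big)
\end{equation}
is invariant under $u\mapsto\lambda^\alpha u(\lambda^4t,\lambda y)$. Its critical
spaces have Sobolev index $-\alpha$, and the energy is supercritical for
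$d>2\alpha+2$.

Large dimensions have a second effect. In the variable $x=d\log|y|$, the radial
Laplacian is approximately $d^2|y|^{-2}(\partial_x^2+\partial_x)$. Thus
$-\Delta^2$ contains the backward diffusion $-\partial_x^2$, and the state $u=0$
is locally unstable in the supremum norm. The nonlinearity stops this
instability at amplitudes of order $(d/|y|)^\alpha$. If the resulting
oscillations invade the region where $u$ is small and reach the origin, then
they produce a singularity. We make this mechanism rigorous.

\subsection{Main results}

\begin{assumption}\label{ass}
The potential $\Phi$ belongs to $C^\infty(\R)$, and
$\Phi'(s)=c_\Phi|s|^{q-1}s+O(1+|s|)$ for some $c_\Phi>0$.
\end{assumption}

An analytic double-well example is
$\Phi(s)=\frac1{q+1}(1+s^2)^{(q+1)/2}-s^2$. The assumption also allows $\Phi$ to
equal $\frac14(1-s^2)^2$ on any prescribed bounded interval.

\begin{theorem}[Finite-time blow-up]\label{main}
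There is $q_0>1$, and for each $q\in(1,q_0)$ there is $d_0(q)$, such that the
following holds. Let $d\ge d_0(q)$, let $\Phi$ satisfy Assumption~\ref{ass}, let
$B\subset\sO$ be a ball, and let $\delta>0$. Then there is $u_0\in C_c^\infty(B)$
with $\|u_0\|_{H^1}<\delta$ for which the smooth solution of \eqref{CH} has
maximal existence time $T<\delta$, and
\[
\lim_{t\uparrow T}\|u(t)\|_{L^\infty(\sO)}=\infty .
\]
\end{theorem}

The main step is the construction of a singular solution of \eqref{pure}.

\begin{theorem}[Discretely self-similar solutions]\label{dss}
For $q$ and $d$ as in Theorem~\ref{main}, there are $\lambda>1$ and a nonzero
radial distributional solution $\ub$ of \eqref{pure} on
$(-\infty,0)\times\R^d$ such that
\[
\ub(\lambda^4t,\lambda y)=-\lambda^{-\alpha}\ub(t,y),\qquad
|\ub|+|y||\nabla\ub|\le C|y|^{-\alpha}.
\]
\end{theorem}

\begin{corollary}[Blow-up with noise]\label{stoch}
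Let $q$, $d$ and $\Phi$ be as in Theorem~\ref{main}.
\begin{enumerate}[label=(\alph*)]
\item Let $\sO$ be a torus and let the noise be
$\varsigma\sum_{n=1}^d\partial_nu\,\dd W^n$, where $\varsigma\in\R$. There is a
deterministic smooth initial datum for which the solution of \eqref{SCH} almost
surely blows up in $L^\infty$ at a deterministic finite time.
\item Let the noise be additive, with finitely many coefficients
$\psi_n\in C_c^\infty(\sO)$. Almost surely there is a datum in
$C_c^\infty(\sO)$, depending on the noise path, whose pathwise solution blows
up. In particular, \eqref{SCH} has no global stochastic flow on
$C(\overline\sO)$.
\end{enumerate}
\end{corollary}

\begin{remark}
The quartic potential, $q=3$, is not covered, and we do not know whether it
admits blow-up in smooth domains. Closeness of $q$ to $1$ is essential in
Lemmas~\ref{quiet} and~\ref{sat}. Our values of $q_0$ and $d_0$ are not
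explicit. We do not prove that $\ub$ is smooth at $y=0$ for $t<0$, so we make no
claim on the blow-up rate in Theorem~\ref{main}.
\end{remark}

\subsection{Main contributions}
To our knowledge, Theorem~\ref{main} is the first example of blow-up for
\eqref{CH} in a smooth domain with a smooth potential that is bounded below. It
shows that linear growth of $\Phi'$ is the exact threshold, in the scale of
powers, for global regularity in all dimensions. It also shows that blow-up does
occur in the supercritical range left open in \cite{AG}.

Blow-up despite a defocusing nonlinearity is known for dispersive equations; see
Tao \cite{Tao}, Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}, Shao, Wei
and Zhang \cite{SWZ}, and Cadiot, Ionescu and Palasek \cite{CIP}. The
constructions in \cite{Tao,CIP} use discrete self-similarity. Our mechanism is
different and comes from pattern formation. A \emph{pulled front} is an invasion
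front whose speed is set by a double root of the linear dispersion relation; see
van Saarloos \cite{vS} and Avery and Scheel \cite{AS}. The ideas that such a
front is pinned where a slowly varying medium becomes absolutely unstable, and
that it acts as a wall for its leading edge, come from this literature, in
particular \cite{PHCC,TPK,vS}. We use no theorem from these works. Selecting
blow-up data by a finite-dimensional topological argument goes back to Bricmont
and Kupiainen \cite{BK} and Merle and Zaag \cite{MZ}.

\subsection*{Overview}
Section~\ref{prelim} reduces \eqref{pure} to an equation on a cylinder and
analyses its dispersion relation. Section~\ref{liou} contains two Liouville
theorems for the limit $d=\infty$. Theorem~\ref{dss} is proved in
Section~\ref{construction}, and Theorem~\ref{main} and Corollary~\ref{stoch} in
Section~\ref{smooth}.

\section{Preliminaries}\label{prelim}

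\subsection{Notation}
Put $g=2f$, $\eps=1/d$ and $\T=\R/2\pi\mathbb Z$. We always assume that
$\alpha\ge24$ and $d\ge C_0\alpha$, where $C_0$ is a large absolute constant. A
function $V(x,\theta)$, $\theta\in\T$, is \emph{antiperiodic} if
$V(x,\theta+\pi)=-V(x,\theta)$. Its Fourier coefficients $V_j(x)$ then vanish for
even $j$. Brackets $\langle\cdot\rangle$ denote the average over $\theta$. We
write $H(s)=\int_0^s\tau g'(\tau)\,\dd\tau=\frac q{q+1}sg(s)$. In compactness
arguments we pass to subsequences without comment.

\subsection{Local solutions}\label{local}
With our boundary conditions,
$\|\Delta e^{-t\Delta^2}\|_{\mathscr L(C(\overline\sO))}\le Ct^{-1/2}$ for
$t\le1$. Hence, for continuous $Z$, the equation
\begin{equation}\label{CHZ}
\partial_tu+\Delta^2u=\Delta\Phi'(u+Z)
\end{equation}
has a unique maximal mild solution for each datum in $C(\overline\sO)$. It
depends continuously on the datum, and its supremum norm tends to infinity if
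its lifetime is finite. On compact subintervals of its lifetime it belongs to
$L^2_tH^2$. It is smooth if $Z=0$ and $u_0\in C_c^\infty(\sO)$.

\subsection{Reduction to a cylinder}
Let $\kappa_0,\xi>0$. For $t<0$ and $r=|y|>0$, define $x$, $\theta$ and $V$ by
\begin{equation}\label{change}
\kappa(x):=\kappa_0e^{4\eps x}=\frac{r^4}{4d^3|t|},\qquad
\theta=\frac{\xi d}4\log|t|,\qquad
u=\Big(\frac{\sqrt2\,d}r\Big)^\alpha V(x,\theta).
\end{equation}
We have $\Delta(r^{-m}V)=d^2r^{-m-2}L_mV$, where
$L_m=(\partial_x-m\eps)(\partial_x+1-(m+2)\eps)$. Since $\alpha q=\alpha+2$,
equation \eqref{pure} becomes
\begin{equation}\label{cyl}
\kappa(x)(V_x-\xi V_\theta)+L_{\alpha+2}L_\alpha V=L_{\alpha+2}\,g(V).
\end{equation}
Antiperiodicity of $V$ is the symmetry of Theorem~\ref{dss} with
$\lambda=e^{\pi/(\xi d)}$. As $d\to\infty$, the coefficient $\kappa$ becomes
locally constant. With $D=\partial_x^2+\partial_x$ and the frequency $\xi_*$
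chosen below, the \emph{limit equation} is
\begin{equation}\label{lim}
\kappa(V_x-\xi_*V_\theta)+D^2V=Dg(V)\quad\text{on }\R\times\T.
\end{equation}

\subsection{Interior estimates}\label{interior}
Given $(x_0,\theta_0)$, solve $\sigma'=\kappa(x_0+\sigma)$, $\sigma(0)=0$, and
put
\begin{equation}\label{frame}
W(t,X)=V\big(x_0+\sigma(t)+X,\ \theta_0-\xi\sigma(t)\big).
\end{equation}
Then $\kappa(V_x-\xi V_\theta)=\varrho W_t$, where
$\varrho=\kappa(x_0+\sigma+X)/\kappa(x_0+\sigma)=1+O(\eps)$ for bounded $X$. So
\eqref{cyl} is uniformly parabolic in one space dimension, whatever the size of
$\kappa$. As $|g'(s)|\le3(1+|s|^{1/12})$, the nonlinearity is subcritical for
$L^\infty_tL^2_X$. The linear interior $L^p$-estimates therefore give the
following. If $W$ solves the equation with a source $h$ in
$(-2,0]\times(-2,2)$, and $\sup_t\|W(t)\|_{L^2}+\|h\|_\infty\le M$, then $W$,
$W_X$ and $W_{XX}$ have H\"older norms at most $C(M)M$ in $(-1,0]\times(-1,1)$.
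The function $C(\cdot)$ is nondecreasing and independent of $q$ and $d$. The
same holds for \eqref{lim} and for the truncated equation \eqref{trunc} below.
These estimates justify all our local limits.

\subsection{The dispersion relation}
If $g(V)$ is replaced by $aV$, then $e^{\nu x+ij\theta}$ solves \eqref{lim}
exactly when $\nu$ is a zero of
\[
P(\nu)=D(\nu)^2-aD(\nu)+\kappa(\nu-i\zeta),\qquad
D(\nu)=\nu^2+\nu,\quad\zeta=j\xi_*.
\]
For $\nu=\gamma+ik$, $b=1+2\gamma$ and $n=\gamma+\gamma^2$, we have
\begin{equation}\label{ReIm}
\Re P=k^4-(1+6n-a)k^2+n^2-an+\kappa\gamma,\qquad
\Im P=(\kappa+2bn-ab)k-2bk^3-\kappa\zeta .
\end{equation}
Let $b_*\in(1.25,1.26)$ be a zero of $6b^3-8b^2-b+2$, and set
\[
\eta=\frac{b_*-1}2,\quad k_*=\frac{\sqrt{3b_*^2-1}}2,\quad
\kappa_*=b_*(4b_*^2-1),\quad\xi_*=\frac{4b_*k_*^3}{\kappa_*},\quad
\nu_*=\eta+ik_*.
\]
Then $0.125<\eta<0.13$, $k_*^2>0.92$, $6.5<\kappa_*<6.75$ and $0.67<\xi_*<k_*$.
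These constants are chosen so that, for $a=0$ and $\kappa=\kappa_*$,
\begin{equation}\label{crit}
P(\eta+ik)=(k^2-k_*^2)^2+i\big(6b_*k_*^2k-2b_*k^3-\kappa_*\zeta\big).
\end{equation}

\begin{lemma}\label{roots}
Let $j$ be odd.
\begin{enumerate}[label=(\alph*)]
\item Let $a=0$ and $\kappa=\kappa_*$. If $|j|\ge3$, then $P$ has no zero with
$\Re\nu=\eta$. If $j=1$, then $P(\nu_*+s)=s^2Q(s)$, where the quadratic
polynomial $Q$ has no zero on $i\R$. Moreover,
$\mu:=4\kappa_*(\nu_*-i\xi_*)/Q(0)$ is not real.
\item Let $a=0$. There is no zero with $-\frac1{10}\le\Re\nu\le\eta$ if
$3\le\kappa\le4.8$, and none with $\Re\nu=\eta$ if $3\le\kappa<\kappa_*$.
\item If $0\le a\le2$ and $\kappa=3$, there is no zero on $i\R$.
\item If $a=2$ and $\kappa=\frac1{10}$, there is no zero with
$-\frac38\le\Re\nu\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By conjugation, assume $\zeta\ge\xi_*$.

(a) The function $6b_*k_*^2k-2b_*k^3$ attains its maximum over $k\ge0$ at $k_*$,
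with value $\kappa_*\xi_*$. So the claims on zeros follow from \eqref{crit}, once
we note that $Q(0)=1+6D(\nu_*)=-4k_*^2+6ib_*k_*\ne0$. This number lies in the
open second quadrant, and $\nu_*-i\xi_*$ lies in the open first quadrant.

(b) For $k\ge0$, we have
$\Im P\le\frac23(\kappa+2bn)^{3/2}(6b)^{-1/2}-0.67\kappa$. Let
$3\le\kappa\le4.8$. If $\gamma\le0$, then $n\le0$ and $b\ge0.8$, so the first
term is at most $\frac23\kappa$. If $\gamma\ge0$, use $b\ge1$ and $2bn\le0.38$.
The resulting bound is convex in $\kappa$. It is negative at both endpoints,
where its first term is less than $1.7$ and $3.21$, respectively. Thus
$\Im P<0$. On the line $\gamma=\eta$ this extends to $\kappa<\kappa_*$, because
$\Im P$ is affine in $\kappa$ and nonpositive at $\kappa_*$.

Now let $k<0$. If $k^2\ge1.7$, then $\Re P\ge1.19-8.6\gamma>0$ for $\gamma\ge0$,
and $\Re P\ge1.19-0.48$ for $\gamma<0$. If $k^2\le1.7$, then $2b(k^2-n)\le4.3$,
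and
\[
\Im P=|k|\big(2b(k^2-n)-\kappa\big)-\kappa\zeta\le1.31\cdot1.3-2.01<0 .
\]

(c) We have $P(0)\ne0$. If $k\ne0$ and $\Re P=0$, then $a=1-k^2$ and $|k|\le1$,
so $\Im P=2k-k^3-3\zeta<0$.

(d) By \eqref{ReIm}, $\Re P>0$ in the strip except at $\nu=0$, and $P(0)\ne0$.
\end{proof}

\section{Liouville theorems for the limit equation}\label{liou}

At the double root $\nu_*$, the leading edge of a front can behave like
$xe^{\nu_*x}$ or like $e^{\nu_*x}$. Our first result excludes the second
possibility.

\begin{lemma}[No steep fronts]\label{steep}
Let $V$ be an antiperiodic solution of \eqref{lim} with $\kappa=\kappa_*$ and
$|V|\le\min\{1,C(1+|x|)e^{\eta x}\}$. If $A=e^{-\nu_*x}V_1$ is bounded on
$(-\infty,0]$, then $V=0$.
\end{lemma}

\begin{proof}
Put $W=e^{-\eta x}V$ and $G=e^{-\eta x}g(V)$. By the interior estimates, $G$ and
$G_x$ decay exponentially as $|x|\to\infty$. By \eqref{crit},
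\begin{equation}\label{Weq}
(\partial_x^2+k_*^2)^2W+2b_*(W_{xxx}+3k_*^2W_x)-\kappa_*\xi_*W_\theta
=D(\eta+\partial_x)G.
\end{equation}
For $|j|\ge3$ we have $|P(\eta+ik)|\ge C^{-1}(1+k^4)$, uniformly in $j$. So the
part of $W$ with $|j|\ge3$ belongs to $L^2(\T;H^3(\R))$. By
Lemma~\ref{roots}(a), $A''$ and $A'''$ decay exponentially. Since $A$ is bounded
on the left, it converges exponentially to some $A_\infty$ as $x\to-\infty$.
Consequently $W\in L^2(\T;H^3(0,\infty))$ and
\[
W-W_\infty\in L^2(\T;H^3(-\infty,0)),\qquad
W_\infty=2\Re\big(A_\infty e^{i(k_*x+\theta)}\big).
\]

Let $\Sigma=W_{xx}+k_*^2W$. Multiplying the left-hand side of \eqref{Weq} by $W$
and averaging over $\theta$ gives $\langle\Sigma^2\rangle+\partial_xJ(W)$, where
\[
J(W)=\big\langle W\Sigma_x-W_x\Sigma+2b_*WW_{xx}-b_*W_x^2
 +3b_*k_*^2W^2\big\rangle .
\]
We have $J(W_\infty)=0$. Integrate against a cutoff which rises from $0$ to $1$
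on $[-2L,-L]$, and let $L\to\infty$. The contribution of $J$ is $O(L^{-1/2})$.
With
\[
w=e^{-2\eta x},\qquad S=e^{\eta x}\Sigma=V_{xx}-2\eta V_x+|\nu_*|^2V,
\]
we obtain
\[
\iint wS^2=\iint wV\,Dg(V)=\iint w\big(-g'(V)V_x^2+2\eta b_*H(V)\big).
\]
Integration by parts also gives
$\iint wSg(V)=\iint w(-g'(V)V_x^2+|\nu_*|^2Vg(V))$. Subtracting these identities
yields
\[
\iint w\Big[\big(S-\tfrac12g(V)\big)^2+|\nu_*|^2Vg(V)-\tfrac14g(V)^2
 -2\eta b_*H(V)\Big]=0 .
\]
As $|V|\le1$, we have $g(V)^2\le2Vg(V)$. Moreover $H(V)\le Vg(V)$, and
$|\nu_*|^2-\frac12-2\eta b_*>0.92-0.5-0.33>0$. Hence $Vg(V)=0$.
\end{proof}

\begin{lemma}\label{quiet}
If $q$ is close enough to $1$, then \eqref{lim} with $\kappa=3$ has no nonzero
antiperiodic solution with $|V|\le1$.
\end{lemma}

\begin{proof}
Otherwise there are such solutions $V^i$ with exponents $q_i\to1$. Let
$m_i=\sup|V^i|$, and translate so that $|V^i(0,0)|\ge m_i/2$. We may assume that
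$2m_i^{q_i-1}\to a\in[0,2]$. Then $V^i/m_i$ converges locally to a nonzero
bounded antiperiodic solution of \eqref{lim} with $g(V)$ replaced by $aV$. Its
Fourier coefficients are bounded solutions of ordinary differential equations
with characteristic polynomials $P$. This contradicts Lemma~\ref{roots}(c).
\end{proof}

\section{Discretely self-similar solutions}\label{construction}

\subsection{Overview and proof strategy}
We look for a solution of \eqref{cyl} with a front near $x=0$, where
$\kappa\approx\kappa_*$. To the right of the front, $V$ is merely bounded. Just
to its left, $V$ is small, and its envelope $e^{-\nu_*x}V_1$ solves an Airy
equation on the scale
\[
\ell=d^{1/3},
\]
with a Dirichlet condition at the front. This determines $\kappa_0$ and $\xi$.
Close to the origin of $\R^d$, that is, for very negative $x$, we use only
energy estimates.

We add a source with a complex amplitude $c$ to the equation and confine $V$ by
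a barrier. For every solution touching the barrier, we compute $c$
asymptotically in terms of the parameters. Borsuk's theorem then provides a
touching solution with $c=0$.

We start with the Airy problem, in which $z,c\in\C$:
\begin{equation}\label{airy}
\sA''=(z-\mu X)\sA+c\psi\ \text{ on }(-\infty,0),\qquad
\sA(0)=0,\qquad\sA\text{ bounded}.
\end{equation}

\begin{lemma}\label{airylem}
There are $\psi\in C_c^\infty((-\infty,0))$, a closed disc $\D$ with centre
$z_0$, and a holomorphic function $c_z$ with the following properties. The only
zero of $c_z$ in $\D$ is a simple zero at $z_0$, and
$|c_z|\|\psi\|_{L^1}\le\frac12$ on $\D$. If $z\in\D$, $\sA$ solves \eqref{airy}
and $m=\int\psi\sA$, then $c=mc_z$. If $m=0$, then $\sA=0$.
\end{lemma}

\begin{proof}
Since $\mu\notin\R$, we have $|\arg\mu^{1/3}|<\pi/3$. So the solutions of the
homogeneous equation which are bounded at $-\infty$ are the multiples of
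$Y_z(X)=\operatorname{Ai}(\mu^{-2/3}z-\mu^{1/3}X)$. Choose $z_0$ with
$Y_{z_0}(0)=0$, and $\psi$ with $\int\psi Y_{z_0}\ne0$. Let $Z_z$ solve the
differential equation with $c=1$ and vanish near $-\infty$. The bounded
solutions are $\sA=sY_z+cZ_z$. Green's formula gives
$Z_{z_0}(0)Y_{z_0}'(0)=-\int\psi Y_{z_0}\ne0$. Thus the map
$(s,c)\mapsto(\sA(0),\int\psi\sA)$ is invertible for $z$ near $z_0$. By Cramer's
rule, $c_z$ is $Y_z(0)$ divided by the determinant. Take $\D$ small.
\end{proof}

\subsection{The truncated problem}
For $z\in\D$, define real numbers $z_1,z_2$ and the parameters $\kappa_0,\xi$ by
\[
z_1(\nu_*-i\xi_*)-i\kappa_*z_2=-Q(0)z,\qquad
\kappa_0=\kappa_*+z_1\ell^{-2},\qquad\xi=\xi_*+z_2\ell^{-2}.
\]
This is possible because $\Re\nu_*\ne0$. Define $x_1<x_2<0$ by
$\kappa_*e^{4\eps x_1}=\frac1{10}$ and $\kappa_*e^{4\eps x_2}=3$. The barrier is
\[
\Gamma(x)=\min\Big\{1,\ \max\big\{e^{-(x-x_2)/10},\ e^{\eta x}\varpi(x)\big\}\Big\},
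\qquad\varpi(x)=1+\min\{\max\{-x,0\},\ell\}.
\]
It equals $1$ outside $(x_2,0)$. For large $d$, the two functions in the maximum
cross at a point where $\kappa<4.75$, since
\[
\frac{0.1\log3+\eta\log\kappa_*}{0.1+\eta}<\log4.75 .
\]

Let $R\ge2|x_1|$. Fix a smooth nondecreasing function $\beta_0$ which equals $0$
on $(-\infty,0]$ and $1$ on $[1,\infty)$. Put $\beta(x)=\beta_0((x-R)/d)$ and
$\kappa_R(x)=\kappa_0\exp(4\eps\int_0^x(1-\beta))$. On $(-R,\infty)\times\T$ we
consider
\begin{equation}\label{trunc}
\begin{gathered}
\kappa_R(V_x-\xi V_\theta)+L_{\alpha+2}L_\alpha V+\beta V
=L_{\alpha+2}\big[(1-\beta)g(V)+2\beta V\big]+h,\\
h=2\Re\big(cQ(0)\ell^{-1}\psi(x/\ell)e^{\nu_*x+i\theta}\big),\qquad
V=V_x=0\text{ at }x=-R.
\end{gathered}
\end{equation}
For $x<R$, this is \eqref{cyl} with the source $h$.

Let $\mathcal X$ be the space of real antiperiodic functions in
$L^2(\T;H^1(-R,\infty))$ which are continuous on $[-R,\infty)\times\T$ and tend
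to zero at infinity. For $K=K(d,R)$ large, the operator
\[
\mathcal A=\kappa_R(\partial_x-\xi\partial_\theta)+L_{\alpha+2}(L_\alpha-2)
 +\beta+K(1-\beta)
\]
is coercive on $H_0^2$ for every Fourier mode. Indeed, the real part of the
symbol of $L_{\alpha+2}(L_\alpha-2)$ is at least $\frac12(k^4-1)$, and
$\kappa_R'\le C(d,R)(1-\beta)$. By parabolic regularity, $\mathcal A^{-1}$ maps
$L^2H^{-1}$ into $L^2H^3\cap H^1H^{-1}$. Coercivity persists with a small
exponential weight, so compactly supported data give exponentially decaying
solutions. Thus \eqref{trunc} is equivalent to
\[
V=\mathcal K_z(V,c):=\mathcal A^{-1}\Big(L_{\alpha+2}\big[(1-\beta)(g(V)-2V)\big]
 +K(1-\beta)V+h\Big).
\]
The map $\mathcal K\colon\mathcal X\times\C\times\D\to\mathcal X$ is continuous,
compact on bounded sets, and odd in $(V,c)$.

A solution $(V,c,z)$ is \emph{admissible} if $|c|\le1$ and $|V|\le\Gamma$ for
$x\ge x_1$. It is \emph{extremal} if, in addition, $|c|=1$ or $|V|=\Gamma$ at
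some point with $x\ge x_1$.

\subsection{Energy estimates near the origin}

\begin{lemma}\label{inner}
Every admissible solution satisfies, with $w_0=e^{3(x-x_1)/4}$,
\begin{gather}
\sup_\theta\int_{-R}^{x_1}\kappa w_0V^2\,\dd x
 +\int_{-R}^{x_1}w_0\langle V^2+V_{xx}^2\rangle\,\dd x\le C,\label{in1}\\
\sup_{\theta}\ \sup_{x_0\ge-R}\int_{x_0}^{x_0+1}V^2\,\dd x\le C(q,d).\label{in2}
\end{gather}
The constant in \eqref{in1} is absolute. For fixed $q,d,R$, the admissible
solutions are bounded in $\mathcal X$.
\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff equal to $1$ for $x\le x_1+10$ and to $0$ for
$x\ge x_1+11$. On the support of $\chi'$, the interior estimates bound $V$,
$V_x$ and $V_{xx}$. Write $L_{\alpha+2}=\partial_x^2+c_1\partial_x-c_2$, where
$\frac34<c_1<1$ and $c_2\ge\alpha\eps/2\ge12\eps$. Let $w$ be one of the two
weights used below, and put $U=\chi V$. Multiply \eqref{trunc} by $w\chi^2V$,
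integrate in $x$, and discard the nonnegative term containing $g'(V)V_x^2$. This
gives
\begin{equation}\label{energy}
\frac\xi2\frac{\dd}{\dd\theta}\int\kappa wU^2
\ge\int wUL_{\alpha+2}L_\alpha U-\frac12\int(\kappa w)'U^2
+\int\chi^2\big[(c_1w'-w'')H(V)+c_2wVg(V)\big]-C.
\end{equation}

\textit{Step 1: Proof of \eqref{in1}.} Take $w=w_0$. The last integral in
\eqref{energy} is nonnegative. By \eqref{ReIm},
$\Re D(-\frac38+ik)^2\ge k^4+(\frac{15}{64})^2$, and $(\frac{15}{64})^2>0.054$. On
the support of $\chi$ we have $\frac12(\kappa w)'\le0.042w$. The coefficients of
$L_{\alpha+2}L_\alpha-D^2$ are $O(\alpha\eps)$. By Plancherel's theorem, the
right-hand side of \eqref{energy} is therefore at least
$C^{-1}\int w(U^2+U_{xx}^2)-C$. Periodicity in $\theta$ now gives \eqref{in1}.

\textit{Step 2: Proof of \eqref{in2}.} Let $M$ be the left-hand side of
\eqref{in2}, which is finite. For $-R\le x_0\le x_1$, take
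$w=\operatorname{sech}(5\eps(x-x_0))$. Then $|c_1w'-w''|\le6\eps w\le c_2w/2$.
The quadratic terms in \eqref{energy} are at least $-C\int wU^2$, and Young's
inequality absorbs them. So the right-hand side is at least
$\eps\int w|U|^{q+1}-C(q,d)$. Since
$\kappa w\le2\kappa(x_0)e^{-\eps|x-x_0|}$, splitting at $|x-x_0|=L$ gives
\[
Y:=\frac1{\kappa(x_0)}\int\kappa wU^2
\le C_L\Big(1+\int w|U|^{q+1}\Big)+Cde^{-\eps L}M.
\]
By periodicity of $Y$, we obtain $\sup_\theta Y\le C(q,d,L)+Cde^{-\eps L}M$.
Taking the supremum over $x_0$ and choosing $L$ large proves \eqref{in2}.

Finally, these bounds and the interior estimates control $(1-\beta)V$ in
$L^\infty L^2\cap L^2H^2$, with constants depending on $q,d,R$. By interpolation
they control $(1-\beta)g(V)$ in $L^2H^1$. Hence $V=\mathcal K_z(V,c)$ is bounded
in $\mathcal X$.
\end{proof}

\subsection{Saturation}

\begin{lemma}\label{sat}
If $q$ is close enough to $1$ and $C_0$ is large enough, then every admissible
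solution satisfies $|V|\le\frac12$ for $x\ge x_1$.
\end{lemma}

\begin{proof}
Otherwise there are admissible solutions with $q\to1$ and $\alpha\eps\to0$, and
points $(x_0,\theta_0)$ with $x_0\ge x_1$ at which $|V|>\frac12$. Along this
sequence, $h\to0$ uniformly, and $g(s)\to2s$ locally uniformly.

Suppose first that $x_0-x_1$ stays bounded. By \eqref{in1} and the interior
estimates, $V(x_1+\cdot,\cdot)$ converges locally to a nonzero solution of
\eqref{lim} with $\kappa=\frac1{10}$ and with $g(V)$ replaced by $2V$. This
solution is bounded for $x\ge0$, and it is square integrable against $e^{3x/4}$
for $x\le0$. Its Fourier coefficients can thus contain only exponentials with
$-\frac38<\Re\nu\le0$. This contradicts Lemma~\ref{roots}(d).

Suppose now that $x_0-x_1\to\infty$, and use the frame \eqref{frame} with
$\kappa_R$. Since $\kappa_R\le1$ for $x\le x_1+d/2$, every compact subset of
$(-\infty,0]\times\R$ eventually corresponds to points with $x\ge x_1$. The
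functions $W$ therefore converge locally to a solution of
\[
W_t+D^2W-2DW+\beta_\infty(t)W=0\quad\text{on }(-\infty,0]\times\R,
\]
with $|W|\le1$, $|W(0,0)|\ge\frac12$ and $0\le\beta_\infty\le1$. The symbol of
$D^2-2D$ has real part $k^4+k^2$. Since $W$ is bounded for all negative times,
the Fourier transform of $W(t,\cdot)$ is supported at $0$. So $W$ depends only
on $t$. It solves $W_t=-\beta_\infty W$ and hence has a fixed sign.

Before the limit, let $t_*<0$ be defined by $\sigma(t_*)=-\pi/\xi$. The times
$t_*$ are bounded, and antiperiodicity gives $W(t_*,\pi/\xi)=-W(0,0)$. In the
limit this is a contradiction.
\end{proof}

We now fix $q_0$ and $C_0$ so that Lemmas~\ref{quiet} and~\ref{sat} apply, and we
fix $q\in(1,q_0)$. From here on, constants may depend on $q$.

\subsection{The leading edge}
Put
\[
A(x)=e^{-\nu_*x}V_1(x),\qquad\sm(V)=\ell^{-1}\int\psi(X)A(\ell X)\,\dd X.
\]

\begin{proposition}\label{edge}
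Every sequence of extremal solutions with $d\to\infty$, and with arbitrary
$R\ge2|x_1|$, has a subsequence along which $z\to\bar z$, $\sm(V)\to m\ne0$ and
$c\to mc_{\bar z}$.
\end{proposition}

\begin{proof}
\textit{Step 1: The Airy limit.} On $[-d/20,0]$ we have $\kappa>5$ and
$\Gamma\le e^{\eta x}\varpi$. The interior estimates and the equation for $V_1$
give $|A|\le\varpi$ and $|A^{(i)}|\le C\varpi$ for $i\le3$. By
Lemma~\ref{roots}(a), that equation reads
\begin{equation}\label{env}
\begin{aligned}
Q(\partial_x)A''={}&-\big[(\kappa-\kappa_*)(\nu_*-i\xi+\partial_x)
 -i\kappa_*(\xi-\xi_*)\big]A+O(\eps\varpi)\\
&+L_{\alpha+2}(\nu_*+\partial_x)G+cQ(0)\ell^{-1}\psi(x/\ell).
\end{aligned}
\end{equation}
Here $L_{\alpha+2}(\nu_*+\partial_x)=e^{-\nu_*x}L_{\alpha+2}e^{\nu_*x}$, and
$G=e^{-\nu_*x}g(V)_1$ satisfies $|G|\le2e^{(q-1)\eta x}\varpi^q$. Since $Q$ has
no imaginary zeros, $Q(\partial_x)$ has an exponentially decaying Green's
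function. Moreover, $Q(\partial_x)^{-1}L_{\alpha+2}(\nu_*+\partial_x)$ is the
identity plus convolution with an exponentially decaying kernel. The homogeneous
terms decay exponentially away from the two ends of the interval. Hence, for
some $\gamma_0>0$,
\begin{equation}\label{second}
|A''(x)|\le C(\ell^{-2}+\eps|x|)\varpi(x)+Ce^{-\gamma_0|x|},\qquad
-d/40\le x\le0.
\end{equation}
Thus $\ell^{-1}A(\ell X)$ converges in $C^1_{\rm loc}((-\infty,0))$ to a function
$\sA$ with $|\sA|\le\min\{|X|,1\}$. Multiply \eqref{env} by $\ell$ and pass to
the limit in distributions. Since
$\ell^2(\kappa-\kappa_*)=z_1+4\kappa_*X+o(1)$, the limit solves \eqref{airy}. By
Lemma~\ref{airylem}, $\sm(V)\to m$ and $c\to mc_{\bar z}$, where
$|mc_{\bar z}|\le\frac12$.

It remains to show that $m\ne0$. As $|c|<1$ for large $d$, there are points
$(x_d,\theta_d)$ at which $|V|=\Gamma$. By Lemma~\ref{sat}, $x_2<x_d<0$.

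\textit{Step 2: The contact point satisfies $\eps x_d\to0$.} Otherwise
$\kappa(x_d)\to\bar\kappa\in[3,\kappa_*)$. If $x_d-x_2$ is bounded, then
$V(x_d+\cdot,\cdot)$ converges to a solution excluded by Lemma~\ref{quiet}. If
$x_d-x_2\to\infty$, then $\Gamma(x_d)\to0$. In this case
$V(x_d+\cdot,\cdot)/\Gamma(x_d)$ converges to a nonzero solution of \eqref{lim}
with $\kappa=\bar\kappa$ and zero right-hand side. The limit is bounded by
$\max\{e^{-x/10},e^{\eta x}\}$, and by $e^{\eta x}$ if $\bar\kappa>4.8$. This
contradicts Lemma~\ref{roots}(b).

If $x_d\to-\infty$, the same normalisation now gives a linear solution with
$\kappa=\kappa_*$ which is bounded by $e^{\eta x}$. By Lemma~\ref{roots}(a), it
is of the form $2\Re(A_\infty e^{\nu_*x+i\theta})$. Therefore
\begin{equation}\label{contact}
|A(x_d)|\ge\big(\tfrac12-o(1)\big)\varpi(x_d)\qquad\text{if }x_d\to-\infty.
\end{equation}

\textit{Step 3: The contact point satisfies $|x_d|\le C\ell$.} Suppose that
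$|x_d|/\ell\to\infty$. Then $\rho=(\eps|x_d|)^{-1/2}$ satisfies
$1\ll\rho\ll\ell$. By \eqref{second}, $\ell^{-1}A(x_d+\rho X)$ converges locally
uniformly to a bounded function $\mathsf B$ on $\R$. By \eqref{contact},
$\mathsf B(0)\ne0$. Multiplying \eqref{env} by $\rho^2/\ell$ gives
$\mathsf B''=\mu\mathsf B$ in the limit. This is impossible, since
$\mu\notin\R$.

\textit{Step 4: Conclusion.} Suppose that $m=0$. Then $\sA=0$, so $A'\to0$
uniformly on $[-C\ell,-\delta\ell]$ for every $\delta>0$. Integrate
\eqref{second} from $-\delta\ell$, and then let $\delta\to0$. This gives
\[
|A'(x)|\le Ce^{-\gamma_0|x|}+o(1),\qquad|A(x)|\le C+o(1)|x|,
\]
uniformly on $[-C\ell,0]$. By \eqref{contact}, $x_d$ must stay bounded. Then $V$
converges locally to a nonzero solution of \eqref{lim} which satisfies the
hypotheses of Lemma~\ref{steep}. This contradiction shows that $m\ne0$.
\end{proof}

\subsection{Existence}
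We use the Leray--Schauder degree and Borsuk's theorem. The latter states that
an odd compact perturbation of the identity has odd degree on a bounded
symmetric neighbourhood of $0$, provided that it has no zero on the boundary
\cite[Ch.~2]{Dei}.

\begin{proof}[Proof of Theorem~\ref{dss}]
Let $\delta=\frac12\min_{\partial\D}|c_z|$. By Proposition~\ref{edge}, there are
$m_0>0$ and $d_0$ such that, for $d\ge d_0$ and all $R\ge2|x_1|$, extremal
solutions satisfy
\begin{equation}\label{ext}
|\sm(V)|\ge m_0,\qquad|c/\sm(V)-c_z|\le\delta .
\end{equation}
Fix such $d$ and $R$. Choose $M$ larger than the $\mathcal X$-bound of
Lemma~\ref{inner}, and let
\[
\mathcal U=\Big\{(V,c)\in\mathcal X\times\C:\ \sup_{x\ge x_1}|V|/\Gamma<1,\ |c|<1,\
\|V\|_{\mathcal X}<M\Big\}.
\]
Every solution on $\partial\mathcal U$ is extremal. Let $\pi_\delta$ be the
radial retraction of $\C$ onto the closed disc of radius $\delta$, and set
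\[
\Xi(V,c,z)=c_z+\pi_\delta\bigg(\frac{(c-\sm(V)c_z)\,\overline{\sm(V)}}
{\max\{|\sm(V)|,m_0\}^2}\bigg).
\]
Then $\Xi\ne0$ for $z\in\partial\D$. By \eqref{ext}, $\Xi=c/\sm(V)$ at extremal
solutions. For $s\ge0$, consider
\[
\mathcal G_s(V,c,z)=\big(V-\mathcal K_z(V,c),\ \sm(V)-s,\ \Xi(V,c,z)\big)
\quad\text{on }\overline{\mathcal U}\times\D.
\]
For large $s$ this map has no zeros.

At a zero of $\mathcal G_0$ we have $\sm(V)=0$. So it does not lie on
$\partial\mathcal U\times\D$, and $\Xi=c_z$ there. We may therefore deform $\Xi$
linearly to $c_z$, and then deform $\mathcal K_z$ to $\mathcal K_{z_0}$, without
creating zeros on the boundary. The result is the product of an odd map on
$\mathcal U$ and the map $c_z$, which has degree $1$. Hence $\mathcal G_0$ has
odd degree.

It follows that some $\mathcal G_s$ has a zero on $\partial\mathcal U\times\D$.
This is an extremal solution with $c=0$. Now let $R\to\infty$. By \eqref{in2} and
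the interior estimates, these solutions converge locally to an antiperiodic
solution $V$ of \eqref{cyl} on $\R\times\T$, with $V$ and $V_x$ bounded. It is
nonzero, because $|\sm(V)|\ge m_0$. Define $\ub$ by \eqref{change}. It has the
stated bounds and symmetry, and it solves \eqref{pure} for $y\ne0$. Since
$d>\alpha+4$, a cutoff at the origin shows that it is a distributional solution
on all of $\R^d$.
\end{proof}

\section{Smooth initial data}\label{smooth}

We prove Theorem~\ref{main} for the more general equation \eqref{CHZ}, with $Z$
continuous. After multiplying $u$ by a constant, we may assume that $c_\Phi=1$.
On a time interval of length at most $1$, we then have
\[
\Phi'(u+Z)=f(u)+h,\qquad|h|\le C(1+|u|).
\]
We centre $B$ at $0$, and we shift time so that the solution starts at a small
negative time. Rescaling $\ub$, we arrange that $\ub(-1)\ne0$. Our aim is to
choose the datum so that $u$ follows $\ub$ for as long as it exists. Since
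$d>2\alpha+4$, the functions $\nabla\ub(t)$ and $f(\ub(t))$ are bounded in
$L^2_{\rm loc}$, uniformly in $t$.

\subsection{Local energy estimate}
Let $\omega\ge2$ be an even power of $\lambda$. All scales $\rho$ below are
integer powers of $\omega$. With $S_\rho v=\rho^\alpha v(\rho\,\cdot)$, we have
$S_\rho\ub(\rho^4t)=\ub(t)$. Fix $\chi\in C_c^\infty(B_2)$ equal to $1$ on $B_1$,
and put
\[
E_\rho(v)=\|\chi S_\rho v\|_{\dot H^{-1}(\R^d)}^2,\qquad
F_\rho(v)=\rho^{-4}\int_{B_1}|\nabla S_\rho v|^2+|S_\rho v|^{q+1}.
\]
We also consider the linearised equation
\begin{equation}\label{lin}
\partial_tv=\Delta\big(-\Delta v+f'(\ub)v\big),\qquad0\le f'(\ub)\le C|y|^{-2}.
\end{equation}
For its solutions, the term $|S_\rho v|^{q+1}$ is omitted from $F_\rho$.

\begin{lemma}\label{cacc}
Let $u$ be a bounded solution of \eqref{CHZ}, and let $v=u-\ub$. If $\rho\le1$,
$B_{2\omega\rho}\subset\sO$ and $\delta\in(0,1)$, then
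\begin{equation}\label{caccineq}
\frac{\dd}{\dd t}E_\rho+C^{-1}F_\rho
\le\delta F_{\omega\rho}
+C_\delta\rho^{-4}\big(E_{\omega\rho}+E_{\omega\rho}^{(q+1)/2}\big)+C.
\end{equation}
Solutions of \eqref{lin} in $L^2_tH^1_{\rm loc}$ satisfy this for all $\rho$,
without the last two terms.
\end{lemma}

\begin{proof}
Rescale to $\rho=1$. The rescaled perturbation obeys
$|h|\le C\rho^2(1+|\ub|+|v|)$. Put $G=f(\ub+v)-f(\ub)$,
$\varphi=(-\Delta)^{-1}(\chi v)$ and
$\Theta=2\nabla\chi\cdot\nabla\varphi+\varphi\Delta\chi$. Then
\[
\frac12\frac{\dd}{\dd t}E_1=\big\langle-\Delta v+G+h,\ -\chi^2v+\Theta\big\rangle .
\]
We have $Gv\ge C^{-1}|v|^{q+1}$. On the support of $\Theta$, the function $\ub$
is bounded, so $|G|\le C(|v|+|v|^q)$ there. Elliptic estimates give
$\|\Theta\|_{H^1}\le C\|v\|_{L^2(B_2)}$. By compactness and Ehrling's lemma,
\[
\|v\|_{L^2(B_2)}\le\delta\|\nabla v\|_{L^2(B_2)}+C_\delta E_\omega^{1/2},\qquad
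\|\Theta\|_{L^{q+1}}\le\delta\|v\|_{L^{q+1}(B_2)}+C_\delta E_\omega^{1/2}.
\]
The terms containing $h$ are at most $C\rho^4+C\|v\|_{L^2(B_2)}^2$. Young's
inequality and rescaling give \eqref{caccineq}. For \eqref{lin}, take
$G=f'(\ub)v$ and $h=0$. Hardy's inequality justifies the computation.
\end{proof}

\subsection{The linearised flow}
For $s>0$, let $\|v\|_s^2=\sum_{j\ge0}\omega^{-2sj}E_{\omega^j}(v)$. Let
$\mathcal Y$ be the Hilbert space with norm $\|\cdot\|_2$. Test functions are
dense in it. Summing the linear form of \eqref{caccineq} gives, for $-1\le t<0$,
\begin{equation}\label{linest}
\|v(t)\|_s^2+\int_{-1}^t\sum_{j\ge0}\omega^{-2sj}F_{\omega^j}(v)
\le C_s\|v(-1)\|_s^2 .
\end{equation}
For test functions as data, \eqref{lin} is solvable by Lions' theorem, with pivot
space $\dot H^{-1}$ and Hardy's inequality. By \eqref{linest}, it is well posed
in $\mathcal Y$, with uniqueness among solutions for which the left-hand side is
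bounded.

\begin{lemma}\label{compact}
Let $-1<t_1<0$ and $0<\sigma<2$. Consider a sequence of functions of the form
\[
v^i(t)=\rho_i^{-\sigma}S_{\rho_i}(u^i-\ub)(\rho_i^4t),\qquad\rho_i\to0,
\]
where the $u^i$ are bounded solutions of \eqref{CHZ}. Suppose that, for each
scale $\rho$,
\[
\sup_{[-1,t_1]}E_\rho(\rho_i^\sigma v^i)+\int_{-1}^{t_1}F_\rho(\rho_i^\sigma v^i)
\le C_\rho\rho_i^{2\sigma}\quad\text{for large }i.
\]
Then a subsequence converges in distributions, at every time, to a solution $v$
of \eqref{lin}, and $E_\rho(v^i(t_1)-v(t_1))\to0$ for every $\rho$. The same
holds for solutions $v^i$ of \eqref{lin} whose data are bounded in $\mathcal Y$.
\end{lemma}

\begin{proof}
Write $\delta_i=\rho_i^\sigma$. Since $f'$ is H\"older continuous with exponent
$q-1$,
\[
\big|f(\ub+\delta_iv^i)-f(\ub)-\delta_if'(\ub)v^i\big|\le C|\delta_iv^i|^q.
\]
Locally, the right-hand side is $O(\delta_i^{2q/(q+1)})=o(\delta_i)$ in
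$L^{1+1/q}$. The rescaled perturbation $h$ is $O(\rho_i^2)=o(\delta_i)$ in $L^2$.
So $v^i$ is locally bounded in $L^2_tH^1$ and equicontinuous in time in a
negative Sobolev space. A subsequence converges weakly at every time, and
strongly in $L^2_{\rm loc}$ at almost every time $t$, to a solution $v$ of
\eqref{lin}. For such $t$, Lemma~\ref{cacc} gives
\[
\limsup_iE_\rho(v^i(t_1))\le E_\rho(v(t))+C\delta+C_\delta(t_1-t).
\]
Let $t\uparrow t_1$, and then $\delta\to0$. Since $E_\rho(v(\cdot))$ is
continuous, the norms converge at $t_1$, and so the convergence is strong. The
linear case is identical.
\end{proof}

For $\Lambda=\omega^N$, define $T\in\mathscr L(\mathcal Y)$ by
$Tv(-1)=S_{1/\Lambda}v(-\Lambda^{-4})$, where $v$ solves \eqref{lin}. By
\eqref{linest},
\[
\|Tv(-1)\|_2\le C\Lambda^{-2}\|v(-1)\|_2+C_\Lambda E_1(v(-\Lambda^{-4}))^{1/2},
\]
where $C$ does not depend on $N$. By Lemma~\ref{compact}, the last term is the
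norm of a compact operator applied to $v(-1)$. Thus the essential spectral
radius of $T$ is at most $2C\Lambda^{-2}$. Fix $N$ so that this is less than
$\Lambda^{-3/2}$.

Choose $\sigma\in[1,\frac32]$ such that $\widetilde T=\Lambda^\sigma T$ has no
spectrum on the unit circle. Let $\Pi$ be the finite-rank spectral projection for
the exterior of this circle. Choose an equivalent norm
$|w|=|\Pi w|+|(1-\Pi)w|$ in which $\widetilde T$ on $\ker\Pi$ and
$\widetilde T^{-1}$ on $\operatorname{ran}\Pi$ have norms at most $\vartheta<1$.
By density, there is a linear map
$\iota\colon\operatorname{ran}\Pi\to C_c^\infty(\R^d)$ with $\Pi\iota=I$.

\subsection{Blow-up}
Fix a small scale $r$ with $B_{2\omega^2r}\subset B$. Put $\rho_k=\Lambda^{-k}$
and $t_k=-\rho_k^4$. For large $n$, choose $\tilde u_n\in C_c^\infty(B)$ so close
to $\chi(\cdot/\omega^2r)\ub(t_n)$ in $H^1$ that their distance is at most
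$\rho_n$ and
\[
E_\rho(\tilde u_n-\ub(t_n))\le\rho_n^4\qquad\text{for }\rho_n\le\rho\le\omega r.
\]
We consider the data
\begin{equation}\label{data}
u(t_n)=\tilde u_n+\rho_n^\sigma S_{1/\rho_n}\iota e,\qquad
e\in\operatorname{ran}\Pi,\quad|e|\le1.
\end{equation}
They belong to $C_c^\infty(B)$, and their $H^1$-norms are at most
$Cr^{d/2-1-\alpha}+o(1)$ as $n\to\infty$. It suffices to show that, for every
large $n$, one of the corresponding solutions does not exist on all of
$[t_n,0]$.

We argue by contradiction and assume that all of them do. With $v=u-\ub$, put
\[
w_k=\rho_k^{-\sigma}S_{\rho_k}\big(\chi(\cdot/r)v(t_k)\big)\in\mathcal Y,\qquad
k\ge n.
\]
Each $w_k$ depends continuously on $e$, and $w_n=\iota e+o(1)$ as $n\to\infty$.

\begin{lemma}\label{approx}
Let $K_0,\delta_0>0$, and let $n$ be large enough. If $|w_j|\le K_0$ for
$n\le j\le k$, then $|w_{k+1}-\widetilde Tw_k|\le\delta_0$.
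\end{lemma}

\begin{proof}
\textit{Step 1: Estimates at all scales.} We claim that
\begin{equation}\label{morrey}
\sup_{[t_k,t_{k+1}]}E_\rho(v)+\int_{t_k}^{t_{k+1}}F_\rho(v)\le C\rho^{2\sigma},
\qquad\rho_{k+1}\le\rho\le r,
\end{equation}
with $C$ independent of $n$, $k$ and $e$. For a small $\epsilon>0$, let
$\tau(\rho)$ be the first of the times $t_j$, $j\ge n$, with
$\rho_j\le\epsilon\rho$. Put
\[
Y_\rho=\sup_{[\tau(\rho),0)}E_\rho(v)+\int_{\tau(\rho)}^0F_\rho(v).
\]
Testing \eqref{CHZ} with the inverse Laplacian of the mean-free part of $u$
bounds $u$ in $L^\infty_t(H^1)^*\cap L^2_tH^1\cap L^{q+1}_{t,y}$, uniformly in $n$
and $e$. So $Y_{\omega r}\le C$. By \eqref{caccineq} and downward induction on
the scale, $Y_\rho\to0$ as $n\to\infty$ for every fixed $\rho\le r$. Here we use
that the initial error and the length of the time interval tend to zero, and
that $\delta$ is arbitrary.

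If $Y_{\omega\rho}\le1$, then \eqref{caccineq} gives
\[
Y_\rho\le CE_\rho(v(\tau(\rho)))+C(\delta+C_\delta\epsilon^4)Y_{\omega\rho}+C\rho^4.
\]
Choose $\delta$, and then $\epsilon$, so that the coefficient of $Y_{\omega\rho}$
is at most $\frac12\omega^{-2\sigma}$. For $\rho\ge\rho_k/\epsilon$, we have
$E_\rho(v(\tau(\rho)))\le C\rho^{2\sigma}$. If $\tau(\rho)=t_n$, this follows from
\eqref{data}. Otherwise $\tau(\rho)=t_j$ with $j\le k$ and
$\rho/\rho_j\le\Lambda/\epsilon$, and it follows from $|w_j|\le K_0$. Thus, for
some constant $K_1$,
\[
Y_\rho\le\tfrac12K_1\rho^{2\sigma}+\tfrac12\omega^{-2\sigma}Y_{\omega\rho}.
\]
Fix a scale $\rho_*\le r$ with $K_1\rho_*^{2\sigma}\le1$. For large $n$, the bound
$Y_\rho\le K_1\rho^{2\sigma}$ holds for $\rho_*\le\rho\le r$. By induction it holds
for all $\rho\in[\rho_k/\epsilon,r]$. The number of remaining scales in
\eqref{morrey} is bounded. For these, integrate \eqref{caccineq} over
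$[t_k,t_{k+1}]$, one scale after another, and use $|w_k|\le K_0$.

\textit{Step 2: Compactness.} Suppose that the lemma fails along a sequence with
$n\to\infty$. By \eqref{morrey}, Lemma~\ref{compact} applies with $\rho_i=\rho_k$
and $t_1=-\Lambda^{-4}$. It also applies to the solutions of \eqref{lin} with
data $w_k$. The two limits have the same initial value, so they agree by
uniqueness. Hence $E_\rho(w_{k+1}-\widetilde Tw_k)\to0$ for every $\rho\ge1$.
Since $\sigma<\frac74$, \eqref{morrey} and \eqref{linest} bound $w_{k+1}$ and
$\widetilde Tw_k$ in the norm $\|\cdot\|_{7/4}$. Their difference therefore tends
to zero in $\mathcal Y$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Lemma~\ref{approx} with $K_0=\|\iota\|+3$ and $\delta_0=(1-\vartheta)/2$. Put
$a_k=w_{k+1}-\widetilde Tw_k$. As long as $|\Pi w_j|\le2$ for $n\le j\le k$,
induction gives $|(1-\Pi)w_k|\le\|\iota\|+1$ and $|a_k|\le\delta_0$.

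Let $\phi\colon[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1]$ and to
$0$ on $[2,\infty)$. Put $\phi_k=\prod_{j=n}^k\phi(|\Pi w_j|)$. The map
\[
e\longmapsto e-\Pi w_n-\sum_{k\ge n}\phi_k\widetilde T^{\,n-k-1}\Pi a_k
\]
is continuous, and its values have norm at most $\frac12+o(1)$. By Brouwer's
theorem it has a fixed point in the unit ball of $\operatorname{ran}\Pi$. For this
$e$, if $\phi_j=1$ for all $n\le j<k$, then
\[
\Pi w_k=-\sum_{j\ge k}\phi_j\widetilde T^{\,k-j-1}\Pi a_j .
\]
Hence $|\Pi w_k|\le\frac12$ and $\phi_k=1$. By induction, $(w_k)$ is bounded.
Therefore
\[
S_{\rho_k}u(t_k)\longrightarrow\ub(-1)\ne0
\]
in distributions. But $u$ is bounded on $[t_n,0]$, so $S_{\rho_k}u(t_k)\to0$.

This contradiction shows that one of the data \eqref{data} has lifetime at most
$|t_n|$. By Subsection~\ref{local}, the supremum norm of its solution tends to
infinity. Choosing $r$ small and $n$ large makes both the $H^1$-norm of the datum
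and the lifetime as small as we wish.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{stoch}]
(a) Write $W=(W^1,\dots,W^d)$. By the It\^o--Wentzell formula, $u$ solves
\eqref{SCH} if and only if $u(t,y-\varsigma W(t))$ solves \eqref{CH} with the
potential $\Phi(s)-\varsigma^2s^2/4$. This potential satisfies
Assumption~\ref{ass}, and translations preserve the supremum norm. Apply
Theorem~\ref{main}.

(b) The stochastic convolution
$Z(t)=\sum_n\int_0^te^{-(t-s)\Delta^2}\psi_n\,\dd W^n(s)$ has continuous paths in
$C(\overline\sO)$, and $u-Z$ solves \eqref{CHZ}. We have proved the blow-up
statement for every continuous $Z$.
\end{proof}

\end{document}
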